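\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algpseudocode}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{rem}{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\lev}{\mathrm{lev}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Learning Reversible Hidden Markov Models in Polynomial Time\\ by Recursive Sketching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Hidden Markov models (HMMs) are a basic model of sequential data. Learning them is as hard as learning parity with noise. The known polynomial-time algorithms therefore either assume that certain matrices are well conditioned, or query the model on prefixes chosen by the learner.

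We show that neither is needed when the hidden chain is stationary and reversible. The law of $N$ consecutive outputs of any such HMM, with $k$ states and alphabet $\Sigma$, can be learned from independent samples to total variation distance $\eps$ in time $\poly(k,N,|\Sigma|,1/\eps)$. There is no assumption on singular values, mixing time or stationary probabilities. The same algorithm learns \emph{every} HMM, and every low-rank distribution on strings, from pairs of independent completions of random prefixes. This replaces the adaptive queries of Liu and Moitra by passive data. The algorithm builds a sketch by recursive tensoring, which resembles the construction of Ahle et al.\ for the polynomial kernel. The rows of the sketch are obtained from the dual solutions of least squares problems posed along single strings.
\end{abstract}

\tableofcontents

\section{Introduction}
A hidden Markov model consists of a Markov chain $S_1,S_2,\ldots$ on $k$ states and outputs $Y_1,Y_2,\ldots$ in a finite alphabet $\Sigma$. Given the states, the outputs are independent, and $Y_i$ is drawn from a distribution attached to $S_i$. In the density estimation problem we see independent copies of $(Y_1,\ldots,Y_N)$ and must approximate their law in total variation distance. Polynomially many samples suffice. However, a polynomial-time algorithm for all HMMs would also learn parities with noise \cite{KMR94,MR06}.

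There are two established ways around this obstacle. The first is to assume that the model is far from degenerate. The algorithms of Mossel and Roch \cite{MR06} and of Hsu, Kakade and Zhang \cite{HKZ12} need transition and output matrices of full rank, and their cost grows as these matrices approach singularity. Later work allows fewer symbols than states, for generic models or under structural conditions \cite{HGKD16,SKLV17}. Such conditions can fail in very simple models, for instance when two states behave almost identically.

Many HMMs that arise in applications have a different property: the hidden chain is \emph{reversible} and is observed in equilibrium. Examples are molecular systems that obey detailed balance \cite{NWPP13}, random walks on undirected graphs seen through vertex labels, and mixtures of i.i.d.\ sources, whose hidden state never moves. Reversibility implies nothing about singular values, so the results above do not cover this class. We know of no earlier assumption-free algorithm that is polynomial in $k$, even for the last example.

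\begin{center}
{\it Can every stationary reversible HMM be learned from samples in polynomial time?}
\end{center}

The second way is to give the learner more power. Mahajan, Kakade, Krishnamurthy and Zhang \cite{MKKZ23} let it choose a prefix and receive a random completion. Their bounds depend on a conditioning parameter. Liu and Moitra \cite{LM25} removed this dependence, for all HMMs and more generally for all distributions of low rank. Their algorithm chooses prefixes adaptively and asks for many completions of each. An ordinary sample, in comparison, is one completion of a random prefix.

\begin{center}
{\it Is adaptivity needed? Do two completions of each random prefix suffice?}
\end{center}

\subsection{Our Contributions}
We show that reversibility suffices and that two completions suffice. One algorithm gives both results. We first fix the terminology.

\begin{defn}[Stationary reversible HMM]
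An HMM with transition matrix $T$ and initial law $\pi$ is \emph{stationary and reversible} if $\pi(s)T(s,s')=\pi(s')T(s',s)$ for all states $s,s'$. The chain need not be irreducible or aperiodic.
\end{defn}

\begin{defn}[$\eps$-hypothesis]\label{def:hyp}
An \emph{$\eps$-hypothesis} for a distribution $P$ is a description of a nonnegative function $\wt P$ with $\|\wt P-P\|_1\le\eps$. The description must allow us to evaluate $\wt P$ in polynomial time and to sample from $\wt P/\|\wt P\|_1$ in expected polynomial time.
\end{defn}

The normalized hypothesis is within total variation distance $\eps$ of $P$. Throughout, $\eps,\delta\in(0,1/2)$, and time is measured in arithmetic operations and square roots (see Remark~\ref{rem:bits}).

\begin{thm}\label{thm:rev}
Let $P$ be the law of $N$ consecutive outputs of a stationary reversible HMM with at most $k$ states and alphabet $\Sigma$. There is an algorithm that, given $k,\eps,\delta$ and independent samples from $P$, runs in time $\poly(k,N,|\Sigma|,1/\eps,\log(1/\delta))$ and outputs an $\eps$-hypothesis for $P$ with probability at least $1-\delta$.
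\end{thm}

If we drop reversibility, or keep a reversible transition matrix but allow any initial law, then the problem is as hard as for general HMMs (Appendix~\ref{app:needed}).

A distribution $P$ on $\Sigma^n$ has \emph{rank at most $k$} if for every $j$ the matrix $(P(wv))_{w\in\Sigma^j,\,v\in\Sigma^{n-j}}$ has rank at most $k$. Every HMM with $k$ states has this property, even if its parameters change with time.

\begin{thm}\label{thm:fork}
Let $P$ be a distribution on $\Sigma^n$ of rank at most $k$. Suppose that for each $0\le j<n$ we are given independent pairs $(v,v')$, each obtained by drawing a prefix of length $j$ from $P$ and then two independent completions of it. There is an algorithm that uses $\poly(k,n,|\Sigma|,1/\eps,\log(1/\delta))$ pairs and time, and with probability at least $1-\delta$ outputs a distribution $q$ with $\|q-P\|_1\le\eps$. The distribution $q$ can be evaluated and sampled in polynomial time.
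\end{thm}

All the pairs can be drawn in advance, and the algorithm never sees the prefixes. A pair costs one ordinary sample and one conditional query, so Theorem~\ref{thm:fork} implies the polynomial bound of \cite{LM25}. With one completion in place of two, we are back at the problem that is as hard as noisy parity.

\begin{thm}\label{thm:prod}
Let $p_1,\ldots,p_k$ be product distributions on $\Sigma^n$, and let $P=\sum_h w_h\,p_h\otimes p_h$ be the law of two independent draws from the same random component. There is an algorithm that, given independent samples from $P$, runs in time $\poly(k,n,|\Sigma|,1/\eps,\log(1/\delta))$ and outputs an $\eps$-hypothesis for $P$ with probability at least $1-\delta$.
\end{thm}

With a single draw, the known algorithms take time $n^{\poly(k)}$ over $\{0,1\}^n$ \cite{FOS08,CM19}, and there is a statistical query lower bound of $n^{\Omega(\sqrt k)}$ \cite{CM19}.

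\paragraph{Application: Mixture Models.} Several mixture models fall under these theorems with ordinary samples.

\begin{cor}\label{cor:mix}
For each of the following distributions, a sampler within total variation distance $\eps$ can be learned from independent samples with probability $1-\delta$. The time is polynomial in $k$, $1/\eps$, $\log(1/\delta)$ and the listed parameters.
\begin{enumerate}
\item Documents of $N$ words drawn from a mixture of $k$ i.i.d.\ sources over $\Sigma$ (parameters $N,|\Sigma|$).
\item Trajectories of length $N$ drawn from a mixture of $k$ stationary reversible Markov chains on $\Sigma$ (parameters $N,|\Sigma|$).
\item A mixture of $k$ products of $n$ Poisson distributions with rates at most $\Lambda$ (parameters $n,\Lambda$).
\end{enumerate}
\end{cor}

All our hypotheses are improper: they are efficient procedures and need not be HMMs. We have not optimized the exponents.

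\subsection{Technical Overview}
Fix a position in the sequence. For a string $v$ of length $t$, let $b_v(h)$ be the probability that the next $t$ outputs are $v$ when the current state is $h$. The functions $b_v$ form a tensor with $|\Sigma|^t$ slices, and they span at most $k$ dimensions. They satisfy a linear recursion $b_{av}=A_ab_v$. Two independent continuations of the same state, which we call a \emph{fork}, have joint law $\ip{b_u}{b_v}$. Forks therefore let us estimate the inner product of any two combinations of the $b_v$ with bounded coefficients. In a stationary reversible chain, the future and the reversed past are a fork.

\paragraph{Recursive Tensoring.} Ahle, Kapralov, Knudsen, Pagh, Velingker, Woodruff and Zandieh \cite{AKK20} showed how to sketch a tensor of high order with only a polynomial dependence on the order. They tensor two short sketches and at once compress the result back to the original length. Each compression is a linear map on a few modes and the identity on the others. The errors of the compressions then add up rather than multiply, and the length of the sketch is governed by a regularized dimension of the data.

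Our sketch has a similar shape. A sketch $\Pi_{t-1}$ for strings of length $t-1$ is tensored with one more symbol, which gives $I_\Sigma\otimes\Pi_{t-1}$. The result is then expressed through a sketch $\Pi_t$ with the original number of rows. The errors are carried to the top by operators of total norm at most $k$, so they add up. Two natural ways of choosing the sketches run into trouble.

\paragraph{Oblivious Sketches.} The sketches of \cite{AKK20} are random and preserve Euclidean norms. A distribution on strings typically has exponentially small Euclidean norm, while one sample is a unit vector. Sampling noise would overwhelm the signal, so the sketch has to be learned.

\paragraph{Greedy Sketches.} One could learn $\Pi_t$ from the approximation already found for length $t-1$. If that approximation has error $\alpha$, it only reliably exposes the directions of size above $\poly(k)\,\alpha$. Dropping the smaller directions may multiply the error by $\poly(k)$ at every level. A lower bound on singular values prevents this, and we have no such bound.

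\paragraph{Our Approach: Compressing Along the Whole String.} For a given string we choose all the compressions together, by solving one least squares problem. Its residuals are the errors of the individual compressions. We can measure their true lengths because forks give us the true inner product. If the optimal cost is small, we obtain a good approximation of $b_v$.

\paragraph{Finding New Rows by Duality.} The optimal multipliers of this problem express its cost, by a telescoping identity, as a sum of inner products with the \emph{true} vectors $b_v$. The vectors they are paired with are almost orthogonal to everything the sketch already captures. We average the multipliers over the symbols that have not yet been read and obtain a short list of bounded functions of $v$. If the average cost is large, one of these functions has a large ridge leverage score, and we add it to the sketch as a row. The identity holds however inaccurate the current hypothesis is, so the errors do not compound. Every new row doubles a determinant in dimension at most $k$, which bounds the number of rows.

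\subsection{Related Work}

\paragraph{Learning from Samples.} Besides the work above, Sharan et al.\ \cite{SKLV18} predict the outputs of any HMM with average KL error $\eps$ from windows of length $O(\log k/\eps)$, at cost $|\Sigma|^{O(\log k/\eps)}$. Rabani, Schulman and Swamy \cite{RSS14} recover the parameters of a mixture of i.i.d.\ sources. That task is different from ours and needs a number of samples exponential in $k$.

\paragraph{Learning with Queries.} The closest earlier result is that of Liu and Moitra \cite{LM25}, who also confront the compounding of errors and control it by convex optimization. Golowich, Liu and Shetty \cite{GLS25} learn models of low logit rank from logit queries. They combine a convex program along the generated string with a potential bound on the number of times a set of test strings is enlarged, and our outer loop has the same shape. The loop itself goes back to the exact learning of automata \cite{Ang87,BBB00}. These algorithms can query the model at individual strings. We can only estimate averages of bounded functions, and the main new step is to produce suitable functions from the multipliers.

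\paragraph{Learned Recursive Sketches.} Li and Liu \cite{LL22} and Diakonikolas and Kane \cite{DK24} use nested projections learned from data to handle high-order moments of mixtures. Polynomial-time density estimation for Gaussian location mixtures was recently obtained in \cite{DD26}. The nested projections of \cite{LL22,DK24} act in a fixed Euclidean geometry, at a cost exponential in the order of the tensor. Here the order is the length of the string.

\paragraph{Other Ingredients.} The positivity of the pairing between past and future is known as reflection positivity \cite{OS73}. Measuring a squared conditional mean with two continuations is the double sampling idea of Baird \cite{Bai95}. Taking conditional expectations of pathwise multipliers is familiar from stochastic programming \cite{RW76}. The determinant argument is standard in linear bandits and online row sampling \cite{APS11,CMP16}.

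\subsection{Organization}
Section~\ref{sec:prelim} introduces a model that covers all three theorems. Section~\ref{sec:construction} defines the sketch and the algorithm. Section~\ref{sec:rank} bounds the size of the sketch. Section~\ref{sec:length} bounds its error and proves Theorem~\ref{thm:fork}. Section~\ref{sec:apps} proves the remaining results.

\section{Preliminaries}\label{sec:prelim}
Let $\sigma=|\Sigma|\ge2$. We number the symbols of a string from the right, so that $x=x_r\cdots x_1$, and $av$ denotes $v$ with the symbol $a$ placed in front. Unmarked norms are Hilbert norms for vectors and operator norms for maps. Adjoints are written as transposes.

\begin{defn}[Source and fork]\label{def:source}
A \emph{source} of length $n$ consists of finitely valued random variables $H_n,\ldots,H_0$ and symbols $X_n,\ldots,X_1\in\Sigma$. First $H_n$ is drawn. Then, for $t=n,\ldots,1$, the pair $(X_t,H_{t-1})$ is drawn from a law that depends only on $t$ and $H_t$. Let $\pi_t$ be the law of $H_t$, restricted to its support, and let $\mu_t$ be the law of $X_t\cdots X_1$. For $v\in\Sigma^t$ put
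\[
b_v(h)=\Pr[X_t\cdots X_1=v\mid H_t=h],\qquad V_t=\mathrm{span}\{b_v:v\in\Sigma^t\}\subseteq L^2(\pi_t).
\]
The source has \emph{rank at most $k$} if $\dim V_t\le k$ for all $t$. A \emph{fork at level $t$} is obtained by drawing $h\sim\pi_t$ and then two independent strings from the law $v\mapsto b_v(h)$.
\end{defn}

A fork equals $(u,v)$ with probability $\ip{b_u}{b_v}$. The constant function $\one=\sum_vb_v$ lies in $V_t$, and $\mu_t(v)=\ip{\one}{b_v}$. For the empty string we have $b_\emptyset=\one$. Define
\[
(A_af)(h)=\E\big[1\{X_t=a\}\,f(H_{t-1})\mid H_t=h\big].
\]
The level $t$ will be clear from the context. Since $A_ab_v=b_{av}$, we regard $A_a$ as a map from $V_{t-1}$ to $V_t$. Jensen's inequality gives $\|A_a\|\le1$. For $w=x_t\cdots x_{s+1}$ we write $A_w=A_{x_t}\cdots A_{x_{s+1}}:V_s\to V_t$, and $A_\emptyset$ is the identity.

\begin{lem}\label{lem:total}
For a source of rank at most $k$ and $0\le s\le t\le n$, we have $\sum_{w\in\Sigma^{t-s}}\|A_w\|\le k$. In particular $\sum_{v\in\Sigma^t}\|b_v\|\le k$.
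\end{lem}
\begin{proof}
Let $\lambda_t^2$ be the sum of the squares of the functions in an orthonormal basis of $V_t$. Then $\E\lambda_t(H_t)^2\le k$, and $|g(h)|\le\lambda_t(h)\|g\|$ for all $g\in V_t$. For unit vectors $f\in V_s$ and $g\in V_t$,
\[
|\ip{g}{A_wf}|=\big|\E[1\{X_t\cdots X_{s+1}=w\}\,g(H_t)f(H_s)]\big|
\le\E[1\{X_t\cdots X_{s+1}=w\}\,\lambda_t(H_t)\lambda_s(H_s)].
\]
The right side bounds $\|A_w\|$. Its sum over $w$ is at most $k$ by Cauchy--Schwarz. The second statement is the case $s=0$.
\end{proof}

\begin{defn}[Test]
A \emph{test} at level $t$ is a randomized procedure $\psi$ that maps $\Sigma^t$ to $[-1,1]$. Its \emph{vector} is $m(\psi)=\sum_{v\in\Sigma^t}\E[\psi(v)]\,b_v\in V_t$.
\end{defn}

The function $m(\psi)$ takes values in $[-1,1]$, so $\|m(\psi)\|\le1$. If $\psi$ is a test at level $t-1$, then $a'v\mapsto1\{a'=a\}\psi(v)$ is a test at level $t$, and its vector is $A_am(\psi)$.

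\begin{defn}[Accurate estimate]
Fix $\gamma>0$. A symmetric matrix $\wh G$ is an \emph{accurate estimate} of a positive semidefinite matrix $G$ if $\Delta=\wh G-G$ satisfies $\gamma^2I\preceq\Delta\preceq3\gamma^2I$.
\end{defn}

An accurate estimate is positive definite. Since $\Delta^2\preceq3\gamma^2\Delta\preceq3\gamma^2\wh G$, it satisfies
\begin{equation}\label{eq:delta}
\|\Delta z\|\le\sqrt3\,\gamma\,(z^\top\wh Gz)^{1/2}\qquad\text{for all }z.
\end{equation}

\begin{lem}\label{lem:gram}
Given $d$ tests at level $t$, we can compute an accurate estimate of the Gram matrix of their vectors, with failure probability at most $\delta'$, by running them on $O(d^2\gamma^{-4}\log(2d/\delta'))$ forks.
\end{lem}
\begin{proof}
If $(U,U')$ is a fork and the tests use independent coins, then $\E[\psi(U)\psi'(U')]=\ip{m(\psi)}{m(\psi')}$. By Hoeffding's inequality, with probability at least $1-\delta'$ all $d^2$ empirical averages have error at most $\gamma^2/d$. The symmetrized matrix of averages then has error at most $\gamma^2$ in operator norm. Add $2\gamma^2I$ to it.
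\end{proof}

For a linear map $M:\RR^D\to V_t$ and $m\in V_t$, the \emph{ridge leverage score} of $m$ is $\lev_M(m)=\ip{m}{(MM^\top+\gamma^2I)^{-1}m}$.

\begin{claim}\label{clm:lev}
We have $\gamma^2\,\lev_M(m)=\min_c\big(\|m-Mc\|^2+\gamma^2\|c\|^2\big)$. Adding $m$ as a column of $M$ multiplies $\det(I+MM^\top/\gamma^2)$ by $1+\lev_M(m)$.
\end{claim}
\begin{proof}
The minimizer is $c=M^\top(MM^\top+\gamma^2I)^{-1}m$, and substituting it gives the first statement. The second is the formula for the determinant of a rank-one update.
\end{proof}

\section{Construction of the Sketch}\label{sec:construction}
Fix a source of length $n$ and rank at most $k$, and an accuracy parameter $\theta\in(0,1/2)$. For $\gamma\in(0,1/3]$, let $D$ be the least positive integer with
\begin{equation}\label{eq:D}
2^D>\big(1+(D+1)/\gamma^2\big)^k.
\end{equation}
Then $D=O(k\log(k/\gamma))$. We can therefore choose $\gamma=1/\poly(n,k,\sigma,1/\theta)$ so that
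\begin{equation}\label{eq:gamma}
6n^2k\,\sigma(\sigma+1)^3D\,\gamma\le\theta^4.
\end{equation}

\begin{defn}[Sketch]\label{def:sketch}
A \emph{sketch} consists of $D$ tests at each level $t=0,\ldots,n$, the first of which is the constant $1$. Let $M_t:\RR^D\to V_t$ be the map whose columns are the vectors of the tests at level $t$. Divide $\RR^{(\sigma+1)D}$ into blocks of length $D$ indexed by $\{*\}\cup\Sigma$, and let $E_*$ and $E_a$ be the inclusions of $\RR^D$ as these blocks. For $t\ge1$ define $W_t:\RR^{(\sigma+1)D}\to V_t$ by
\[
W_tE_*=M_t,\qquad W_tE_a=A_aM_{t-1}\quad(a\in\Sigma),
\]
and let $G_t=W_t^\top W_t$.
\end{defn}

Thus $M_te_1=\one$. If $\Pi_t$ is the $D\times\sigma^t$ matrix of expected values of the tests at level $t$, then the columns of $W_t$ correspond to the rows of $\Pi_t$ and of $I_\Sigma\otimes\Pi_{t-1}$. All of them are vectors of tests, so Lemma~\ref{lem:gram} applies to $G_t$. In the rest of this section we fix positive definite estimates $\wh G_1,\ldots,\wh G_n$. The next two definitions depend only on these matrices.

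\paragraph{Sketching a String.} We define the sketch of a string together with a hypothesis $q_r$ for $\mu_r$, by induction on the length $r$. We start from $q_0(\emptyset)=1$.

\begin{defn}[Path program and hypothesis]\label{def:path}
Let $1\le r\le n$, and let $Q_r$ be the distribution on $\Sigma^r$ with $Q_r(av)=q_{r-1}(v)/\sigma$. For $x=x_r\cdots x_1$, write $v_t=x_t\cdots x_1$, and let $\omega_t$ be the probability under $Q_r$ of the suffix $v_t$. That is, $\omega_t=q_t(v_t)$ for $t<r$ and $\omega_r=Q_r(x)$. The \emph{path program} of $x$ is
\begin{equation}\label{eq:path}
J(x)=\min_{c_1,\ldots,c_r\in\RR^D}\ \sum_{t=1}^r\frac{z_t^\top\wh G_tz_t}{\omega_t^2},
\qquad\text{where }z_t=E_*c_t-E_{x_t}c_{t-1}\text{ and }c_0=e_1.
\end{equation}
The \emph{sketch of $x$} is the optimal vector $c(x)=c_r$, and its \emph{estimated probability} is
\[
p(x)=\max\{0,\ e_1^\top E_*^\top\wh G_rE_*c(x)\}.
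\]
For $v\in\Sigma^{r-1}$, let $\bar p(\cdot\mid v)$ be the distribution on $\Sigma$ proportional to $a\mapsto p(av)$, or the uniform distribution if all these numbers vanish. Put
\[
q_r(av)=q_{r-1}(v)\,q(a\mid v),\qquad q(a\mid v)=(1-\theta)\,\bar p(a\mid v)+\theta/\sigma .
\]
\end{defn}

The objective in \eqref{eq:path} is strictly convex, so the minimizer is unique. Also $J(x)>0$, because $z_1\ne0$. The vector $E_{x_t}c_{t-1}$ is the previous sketch tensored with the new symbol, and $c_t$ is its compression. The error of this compression is
\begin{equation}\label{eq:resid}
W_tz_t=M_tc_t-A_{x_t}M_{t-1}c_{t-1}.
\end{equation}

\paragraph{Candidates for New Rows.} From now on $z_t$ refers to the minimizer. Put $y_t=z_t/\omega_t^2$. Differentiating \eqref{eq:path} with respect to $c_t$ gives
\begin{equation}\label{eq:opt}
E_*^\top\wh G_ty_t=E_{x_{t+1}}^\top\wh G_{t+1}y_{t+1}\quad(1\le t<r),\qquad E_*^\top\wh G_ry_r=0 .
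\end{equation}
For $1\le t\le n$, let $Z_t$ be the space of tuples $\zeta=(\zeta_*,(\zeta_a)_{a\in\Sigma})$ of vectors in $\RR^{(\sigma+1)D}$ such that
\begin{equation}\label{eq:Z}
E_*^\top\wh G_t\zeta_*=\sum_aE_a^\top\wh G_{t+1}\zeta_a .
\end{equation}
Give $Z_t$ the inner product whose norm is $|\zeta|^2=\zeta_*^\top\wh G_t\zeta_*+\sum_a\zeta_a^\top\wh G_{t+1}\zeta_a$. For $t=n$ the components $\zeta_a$ and all terms containing them are omitted. The dimension of $Z_t$ is at most $(\sigma+1)^2D$. Fix an orthonormal basis $(f_{t,j})_j$ of it.

For $x\in\Sigma^r$ and $t\le r$, let $\zeta^t(x)$ be the tuple with
\[
\zeta^t_*=\frac{\omega_t\,y_t}{\sqrt{J(x)}},\qquad
\zeta^t_{x_{t+1}}=\frac{\omega_t\,y_{t+1}}{\sqrt{J(x)}}\quad\text{if }t<r,
\]
and all other components zero. By \eqref{eq:opt}, it lies in $Z_t$.

\begin{defn}[Candidates]\label{def:cand}
Let $L=\sigma/\theta$. For $1\le t\le r\le n$ and each $j$, the \emph{candidate} $\varphi_{r,t,j}$ acts on $v\in\Sigma^t$ as follows. It draws $x$ from $Q_r$ conditioned on having the suffix $v$, and returns $\ip{f_{t,j}}{\zeta^t(x)}_{Z_t}/L$.
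\end{defn}

\begin{lem}\label{lem:eff}
Every candidate is a test. Given $\wh G_1,\ldots,\wh G_n$, one can run a candidate, compute $c(x)$, and evaluate or sample $q_r$ and $Q_r$, all in time $\poly(n,\sigma,D)$.
\end{lem}
\begin{proof}
Under $Q_r$, each symbol has conditional probability at least $\theta/\sigma$ given the suffix to its right. Hence $\omega_t/\omega_{t+1}\le L$, and
\[
|\zeta^t(x)|^2=\frac1{J(x)}\left(\frac{z_t^\top\wh G_tz_t}{\omega_t^2}+\frac{\omega_t^2}{\omega_{t+1}^2}\cdot\frac{z_{t+1}^\top\wh G_{t+1}z_{t+1}}{\omega_{t+1}^2}\right)\le L^2,
\]
where the second term is absent if $t=r$. So a candidate returns a number in $[-1,1]$.

To compute $q(\cdot\mid v)$ we solve $\sigma$ least squares problems with at most $nD$ unknowns each. Their weights are determined by the probabilities of the suffixes of $v$. We process a string from right to left and store these probabilities. Evaluating or extending a string then takes $O(n\sigma)$ least squares problems. The bases $(f_{t,j})_j$ are found by Gaussian elimination and Gram--Schmidt.
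\end{proof}

Algorithm~\ref{alg:main} adds candidates to the sketch until none has a large leverage score. A test is stored as its indices $(r,t,j)$ together with the matrices $\wh G_1,\ldots,\wh G_n$ and the bases from the round that created it. Its vector never changes afterwards, and running it does not involve running any other test.

\begin{algorithm}[h]
\caption{\textsc{Learning a Sketch from Forks}}\label{alg:main}
{\bf input}: forks at levels $1,\ldots,n$; parameters $\theta,\gamma,D$\\
{\bf output}: a sketch and estimates $\wh G_1,\ldots,\wh G_n$
\begin{algorithmic}[1]
\State At every level, put the constant $1$ in the first slot and the zero test in the $D-1$ unused slots.
\State Estimate $G_1,\ldots,G_n$ from fresh forks by Lemma~\ref{lem:gram}.\label{line:est}
\For{each candidate $\varphi=\varphi_{r,t,j}$ defined by these estimates}
\State Estimate the Gram matrix of $m(\varphi)$ and the columns of $M_t$ from fresh forks. Call it $\wh\Gamma$.
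\State Compute $\ell=\gamma^{-2}\min_{c\in\RR^D}(1,-c)^\top\wh\Gamma\,(1,-c)$.
\State If $\ell>6$, put $\varphi$ in an unused slot at level $t$ and go to line~\ref{line:est}.
\EndFor
\State \Return the sketch and the current estimates.
\end{algorithmic}
\end{algorithm}

The algorithm aborts if an estimate is not positive definite, or if it needs an unused slot and there is none.

\section{Nearly Linear Dependence of the Sketch Size on the Rank $k$}\label{sec:rank}
In this section we show that $D=O(k\log(k/\gamma))$ slots per level are enough.

\begin{defn}[Saturated sketch]
A sketch with estimates $\wh G_1,\ldots,\wh G_n$ is \emph{saturated} if the estimates are accurate and $\lev_{M_t}(m(\varphi_{r,t,j}))\le5$ for all the candidates they define.
\end{defn}

\begin{lem}\label{lem:sat}
Algorithm~\ref{alg:main} can be run with $\poly(n,k,\sigma,1/\theta,\log(1/\delta))$ forks and time, so that it returns a saturated sketch with probability at least $1-\delta$.
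\end{lem}
\begin{proof}
Every round but the last fills a slot, so there are at most $nD$ rounds. A round estimates at most $n+n^2(\sigma+1)^2D$ Gram matrices. Each estimate uses fresh forks. By Lemma~\ref{lem:gram} and a union bound, polynomially many forks make all of them accurate with probability at least $1-\delta$. The running time is polynomial by Lemma~\ref{lem:eff}. Assume from now on that all estimates are accurate.

Consider a candidate with vector $m$ at level $t$. The quantity minimized by the algorithm lies between $\|m-M_tc\|^2+\gamma^2(1+\|c\|^2)$ and $\|m-M_tc\|^2+3\gamma^2(1+\|c\|^2)$. Claim~\ref{clm:lev} gives
\[
\lev_{M_t}(m)+1\le\ell\le3\,\lev_{M_t}(m)+3 .
\]
So a rejected candidate has score at most $5$, and an accepted one has score greater than $1$.

By Claim~\ref{clm:lev}, accepting a candidate at level $t$ at least doubles $\det(I+M_tM_t^\top/\gamma^2)$, which is initially at least $1$. Suppose the algorithm runs out of slots at this level. Then the constant test and $D$ accepted candidates give a determinant of at least $2^D$. These are $D+1$ vectors of norm at most $1$ in a space of dimension at most $k$. The determinant is therefore at most $(1+(D+1)/\gamma^2)^k$, which contradicts \eqref{eq:D}. Hence the algorithm does not abort, and in its last round it rejects every candidate.
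\end{proof}

\section{Polynomial Dependence on the Length $n$}\label{sec:length}
In this section we show that a saturated sketch approximates most of the vectors $b_x$, and we deduce Theorem~\ref{thm:fork}. Fix a saturated sketch and write $\Delta_t=\wh G_t-G_t$. Section~\ref{sec:primal} bounds the error for a string by the cost of its path program. Section~\ref{sec:dual} bounds the average cost. Section~\ref{sec:tv} combines the two bounds.

\subsection{Propagating the Errors Through the Recursion}\label{sec:primal}

\begin{lem}\label{lem:primal}
For each $1\le r\le n$ there is a function $\rho:\Sigma^r\to[1,\infty)$ with $\E_{x\sim Q_r}\rho(x)\le nk$ such that, for every $x\in\Sigma^r$,
\[
\|M_rc(x)-b_x\|\le\rho(x)\sqrt{J(x)}\,Q_r(x),\qquad
\|c(x)\|\le\sqrt{J(x)}\,Q_r(x)/\gamma .
\]
\end{lem}
\begin{proof}
Write $w_t=x_r\cdots x_{t+1}$, so that $x=w_tv_t$. By \eqref{eq:resid} and $M_0c_0=b_\emptyset$, we have the telescoping sum
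\[
M_rc_r-b_x=\sum_{t=1}^rA_{w_t}W_tz_t .
\]
Since $G_t\preceq\wh G_t$, we have $\|W_tz_t\|^2\le z_t^\top\wh G_tz_t\le\omega_t^2J(x)$. The first bound follows with
\[
\rho(x)=\frac1{Q_r(x)}\sum_{t=1}^r\|A_{w_t}\|\,\omega_t .
\]
The term $t=r$ shows that $\rho\ge1$. For fixed $t$, the weight $\omega_t$ depends only on $v_t$ and sums to $1$ over $v_t$. Hence $\E_{Q_r}\rho=\sum_t\sum_{w\in\Sigma^{r-t}}\|A_w\|\le nk$ by Lemma~\ref{lem:total}. The second bound follows from $\gamma^2\|c_r\|^2\le\gamma^2\|z_r\|^2\le z_r^\top\wh G_rz_r\le\omega_r^2J(x)$.
\end{proof}

\subsection{The Average Cost of the Path Program}\label{sec:dual}
Define the linear map $K_t:Z_t\to V_t$ by
\[
K_t\zeta=W_t\zeta_*-\sum_aA_a^\top W_{t+1}\zeta_a .
\]
This map is unknown to the algorithm and appears only in the analysis. We first show that its range is almost orthogonal to every vector of small leverage score.

\begin{lem}\label{lem:orth}
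Let $\zeta\in Z_t$ with $|\zeta|=1$, and let $m\in V_t$ with $\lev_{M_t}(m)\le5$. Then $|\ip{K_t\zeta}{m}|\le5\gamma\sqrt{\sigma+1}$.
\end{lem}
\begin{proof}
Let $s=(\zeta_*^\top\wh G_t\zeta_*)^{1/2}+\sum_a(\zeta_a^\top\wh G_{t+1}\zeta_a)^{1/2}$. By Cauchy--Schwarz, $s\le\sqrt{\sigma+1}$. Since $\|A_a\|\le1$ and the estimates dominate the Gram matrices, $\|K_t\zeta\|\le s$. Next, Definition~\ref{def:sketch} and then \eqref{eq:Z} give
\[
M_t^\top K_t\zeta=E_*^\top G_t\zeta_*-\sum_aE_a^\top G_{t+1}\zeta_a
=-E_*^\top\Delta_t\zeta_*+\sum_aE_a^\top\Delta_{t+1}\zeta_a .
\]
By \eqref{eq:delta}, this vector has norm at most $\sqrt3\,\gamma s$. By Claim~\ref{clm:lev} we can write $m=M_tc+e$ with $\|e\|^2+\gamma^2\|c\|^2\le5\gamma^2$. Therefore
\[
|\ip{K_t\zeta}{m}|\le s\,\big(\sqrt3\,\gamma\|c\|+\|e\|\big)\le2\sqrt5\,\gamma s\le5\gamma\sqrt{\sigma+1}.\qedhere
\]
\end{proof}

The next lemma is the main step of the analysis. It makes no assumption about how close $Q_r$ is to $\mu_r$.

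\begin{lem}\label{lem:dual}
For each $1\le r\le n$ we have $\E_{x\sim Q_r}\sqrt{J(x)}\le\theta^3/(nk)$.
\end{lem}
\begin{proof}
Fix $x$ and write $J=J(x)$. We expand $z_t$ in $J=\sum_tz_t^\top\wh G_ty_t$. By \eqref{eq:opt}, the terms that contain $c_1,\ldots,c_r$ cancel, which leaves
\[
J=-e_1^\top E_{x_1}^\top\wh G_1y_1 .
\]
We have $W_1E_{x_1}e_1=A_{x_1}\one=b_{v_1}$. Also, \eqref{eq:delta} gives $\|\Delta_1y_1\|\le\sqrt3\,\gamma\sqrt J/\omega_1$. Writing $\wh G_1=W_1^\top W_1+\Delta_1$, we get
\begin{equation}\label{eq:J1}
J\le-\ip{W_1y_1}{b_{v_1}}+\sqrt3\,\gamma\sqrt J/\omega_1 .
\end{equation}
The true vectors satisfy $b_{v_{t+1}}=A_{x_{t+1}}b_{v_t}$ exactly. By the definitions of $K_t$ and $\zeta^t$,
\[
\frac{\sqrt J}{\omega_t}\,\ip{K_t\zeta^t(x)}{b_{v_t}}=\ip{W_ty_t}{b_{v_t}}-\ip{W_{t+1}y_{t+1}}{b_{v_{t+1}}},
\]
where the last term is absent for $t=r$. The sum of the right sides over $t$ is $\ip{W_1y_1}{b_{v_1}}$. We substitute this into \eqref{eq:J1} and divide by $\sqrt J$:
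\begin{equation}\label{eq:J2}
\sqrt{J(x)}\le\frac{\sqrt3\,\gamma}{\omega_1}-\sum_{t=1}^r\frac{\ip{K_t\zeta^t(x)}{b_{v_t}}}{\omega_t}.
\end{equation}

Now let $x\sim Q_r$. Recall that $\omega_t$ is the probability of the suffix $v_t$, and that every suffix has positive probability. Hence $\E[1/\omega_1]=\sigma$. By Definition~\ref{def:cand},
\[
\E[\zeta^t(x)\mid v_t=v]=L\sum_j\E[\varphi_{r,t,j}(v)]\,f_{t,j},
\]
and so
\[
\E\,\frac{\ip{K_t\zeta^t(x)}{b_{v_t}}}{\omega_t}
=\sum_{v\in\Sigma^t}\big\langle K_t\,\E[\zeta^t(x)\mid v_t=v],\,b_v\big\rangle
=L\sum_j\ip{K_tf_{t,j}}{m(\varphi_{r,t,j})}.
\]
The sketch is saturated, so Lemma~\ref{lem:orth} applies to each of the at most $(\sigma+1)^2D$ terms on the right. Taking expectations in \eqref{eq:J2} gives
\[
\E\sqrt{J(x)}\le\sqrt3\,\gamma\sigma+5nLD(\sigma+1)^{5/2}\gamma\le6nLD(\sigma+1)^3\gamma .
\]
Since $L=\sigma/\theta$, the right side is at most $\theta^3/(nk)$ by \eqref{eq:gamma}.
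\end{proof}

\subsection{Accuracy of the Hypothesis}\label{sec:tv}
Call $x\in\Sigma^r$ \emph{good} if $\rho(x)\sqrt{J(x)}\le\theta$, and \emph{bad} otherwise.

\begin{cor}\label{cor:good}
The bad strings of length $r$ have $Q_r$-probability at most $\theta$. Every good string $x$ satisfies
\[
\|M_rc(x)-b_x\|\le\theta Q_r(x),\qquad\|c(x)\|\le\theta Q_r(x)/\gamma,\qquad|p(x)-\mu_r(x)|\le2\theta Q_r(x).
\]
\end{cor}
\begin{proof}
By Cauchy--Schwarz and Lemmas~\ref{lem:primal} and~\ref{lem:dual},
\[
\E\big[(\rho\sqrt J)^{1/2}\big]\le\big(\E\rho\cdot\E\sqrt J\big)^{1/2}\le\theta^{3/2}.
\]
Markov's inequality gives the first claim. The first two bounds for good strings follow from Lemma~\ref{lem:primal} and $\rho\ge1$. For the third, note that
\[
e_1^\top E_*^\top\wh G_rE_*c(x)-\mu_r(x)=\ip{\one}{M_rc(x)-b_x}+e_1^\top E_*^\top\Delta_rE_*c(x).
\]
The absolute value of the right side is at most $(1+3\gamma)\theta Q_r(x)\le2\theta Q_r(x)$. Replacing a negative estimate by $0$ can only reduce the error.
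\end{proof}

\begin{lem}\label{lem:tv}
For each $0\le r\le n$ we have $\|q_r-\mu_r\|_1\le5r\sigma\theta$.
\end{lem}
\begin{proof}
The case $r=0$ is trivial. For $r\ge1$ and $v\in\Sigma^{r-1}$, let $\mu(a\mid v)=\mu_r(av)/\mu_{r-1}(v)$, choosing any distribution if $\mu_{r-1}(v)=0$. Let $\nu=\min\{q_{r-1},\mu_{r-1}\}$. Splitting each of $q_{r-1}$ and $\mu_{r-1}$ into $\nu$ and a remainder gives
\begin{equation}\label{eq:step}
\|q_r-\mu_r\|_1\le\|q_{r-1}-\mu_{r-1}\|_1+\sum_v\nu(v)\,\|q(\cdot\mid v)-\mu(\cdot\mid v)\|_1 .
\end{equation}
The strings $v$ for which some $av$ is bad have $q_{r-1}$-probability at most $\sigma\theta$. They contribute at most $2\sigma\theta$ to the sum.

For any other $v$, Corollary~\ref{cor:good} gives $\sum_a|p(av)-\mu_r(av)|\le2\theta q_{r-1}(v)$. Let $s=\sum_ap(av)$. Then $p(av)=s\,\bar p(a\mid v)$ and $|s-\mu_{r-1}(v)|\le2\theta q_{r-1}(v)$. By the triangle inequality,
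\[
\mu_{r-1}(v)\,\|\bar p(\cdot\mid v)-\mu(\cdot\mid v)\|_1\le4\theta q_{r-1}(v).
\]
Also $\|q(\cdot\mid v)-\bar p(\cdot\mid v)\|_1\le2\theta$. So these strings contribute at most $6\theta$. The sum in \eqref{eq:step} is at most $(2\sigma+6)\theta\le5\sigma\theta$, and the lemma follows by induction.
\end{proof}

We can now prove the result on two completions.

\begin{proof}[Proof of Theorem~\ref{thm:fork}]
Let $X_n\cdots X_1$ have law $P$, and let $H_t=X_n\cdots X_{t+1}$ be its prefix of length $n-t$. This is a source with $\mu_n=P$. Here $b_v(w)=P(wv)/\pi_t(w)$, so $\dim V_t$ is the rank of the matrix $(P(wv))$ and is at most $k$. The given pairs for prefixes of length $n-t$ are forks at level $t$.

Run Algorithm~\ref{alg:main} with $\theta=\eps/(5n\sigma)$ and output $q_n$. By Lemma~\ref{lem:sat}, the sketch is saturated with probability at least $1-\delta$. In that case $\|q_n-P\|_1\le\eps$ by Lemma~\ref{lem:tv}. The time bounds are those of Lemmas~\ref{lem:eff} and~\ref{lem:sat}.
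\end{proof}

\begin{rem}[Precision]\label{rem:bits}
The algorithm does not exploit unlimited precision. The proofs use only that $q(\cdot\mid v)$ is a fixed function of $v$, has entries $\Omega(\theta/\sigma)$, and is within $O(\theta)$ of $\bar p(\cdot\mid v)$. It can therefore be rounded to $O(\log(\sigma/\theta))$ bits. Computing a candidate to within $\gamma$ moves its vector by at most $\gamma$, and changes the square root of its leverage score by at most $1$. These roundings affect only the constants. After them, every path program is a rational linear system of polynomial bit length.
\end{rem}

\section{Reversible Hidden Markov Models and Mixtures}\label{sec:apps}
A sample from a reversible HMM provides forks of only half its length. To learn the law of the whole sample, we sketch its two halves separately and then join them.

\begin{defn}[Joined source]
Take a source of length $n$ and a finite set $\Xi$. Let $(H,C,H')$ be random, with $C\in\Xi$, such that $H$ and $H'$ both have law $\pi_n$. Given this triple, draw $U,U'\in\Sigma^n$ independently from the laws $u\mapsto b_u(H)$ and $u\mapsto b_u(H')$. We call the law of $(U,C,U')$ a \emph{join} of the source.
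\end{defn}

\begin{lem}\label{lem:join}
Let $P$ be a join of a source of rank at most $k$. Given forks and samples from $P$, we can compute an $\eps$-hypothesis for $P$ with probability at least $1-\delta$ in time $\poly(n,k,\sigma,|\Xi|,1/\eps,\log(1/\delta))$.
\end{lem}
\begin{proof}
Put $R=(4\sigma k/\eps)^2$ and $\theta=\eps/(2B)$, where $B=2k+1+|\Xi|+2|\Xi|R+10n\sigma$. Compute a saturated sketch, with failure probability at most $\delta/2$, and write $Q=Q_n$ and $M=M_n$.

For $f,g\in V_n$ let $\beta_\xi(f,g)=\E[1\{C=\xi\}f(H)g(H')]$. Then
\begin{equation}\label{eq:beta}
P(u,\xi,u')=\beta_\xi(b_u,b_{u'}),\qquad\sum_\xi|\beta_\xi(f,g)|\le\|f\|\,\|g\|.
\end{equation}
Let $\Gamma_\xi$ be the $D\times D$ matrix with entries $\beta_\xi(Me_i,Me_j)$. If $\psi_1,\ldots,\psi_D$ are the tests at level $n$, these entries equal $\E[1\{C=\xi\}\psi_i(U)\psi_j(U')]$. By Hoeffding's inequality, polynomially many fresh samples from $P$ give matrices $\wh\Gamma_\xi$ with $\|\wh\Gamma_\xi-\Gamma_\xi\|\le\gamma^2$ for all $\xi$, with failure probability at most $\delta/2$.

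Let $\wt P(u,\xi,u')$ be the point of the interval $[0,RQ(u)Q(u')]$ nearest to $c(u)^\top\wh\Gamma_\xi c(u')$. We compare it with $P^\circ(u,\xi,u')=\min\{P(u,\xi,u'),RQ(u)Q(u')\}$.

\paragraph{Distance from $\wt P$ to $P^\circ$.} Projection onto an interval does not increase distances. If $u$ and $u'$ are good, then \eqref{eq:beta} and Corollary~\ref{cor:good} give
\[
\sum_\xi|\wt P-P^\circ|(u,\xi,u')\le\theta Q(u)\|b_{u'}\|+\theta Q(u')\|b_u\|+(1+|\Xi|)\,\theta^2Q(u)Q(u').
\]
By Lemma~\ref{lem:total}, the sum over good pairs is at most $2k\theta+(1+|\Xi|)\theta^2$. The other pairs have probability at most $2\theta$ under $Q\otimes Q$, so they contribute at most $2|\Xi|R\theta$.

\paragraph{Distance from $P^\circ$ to $P$.} Let $F=\{u:\|b_u\|>\sqrt R\,Q(u)\}$. By \eqref{eq:beta}, $P^\circ$ and $P$ agree unless $u\in F$ or $u'\in F$. Both $U$ and $U'$ have law $\mu_n$, so $\|P-P^\circ\|_1\le2\mu_n(F)$. Lemma~\ref{lem:total} gives $Q(F)\le k/\sqrt R$. Since $q_n\le\sigma Q$, Lemma~\ref{lem:tv} gives
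\[
\|P-P^\circ\|_1\le2\sigma k/\sqrt R+10n\sigma\theta=\eps/2+10n\sigma\theta .
\]
Adding the two distances, we get $\|\wt P-P\|_1\le\eps/2+B\theta=\eps$.

\paragraph{Runtime.} We evaluate $\wt P$ by Lemma~\ref{lem:eff}. To sample, draw $u,u'$ from $Q$ and $\xi$ uniformly, and accept with probability $\wt P(u,\xi,u')/(RQ(u)Q(u'))$. An accepted triple has law $\wt P/\|\wt P\|_1$. Each trial succeeds with probability at least $(1-\eps)/(|\Xi|R)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rev}]
If $N\le2$, output the empirical distribution. Otherwise let $n=\lfloor(N-1)/2\rfloor$. Extend the stationary chain to time $0$, and define a source by $H_t=S_{n-t}$ and $X_t=Y_{n-t+1}$. Then $\pi_t=\pi$ for all $t$, and the rank is at most $k$. For $v\in\Sigma^t$, the value $b_v(s)$ is the probability that the $t$ outputs following a visit to $s$ are $v$.

Condition on $S_i=s$. The outputs after time $i$ and the outputs before time $i$ are then independent. The transition probabilities of the time-reversed chain are $\pi(s')T(s',s)/\pi(s)=T(s,s')$. Hence $Y_{i-1}\cdots Y_{i-t}$ and $Y_{i+1}\cdots Y_{i+t}$ both have law $v\mapsto b_v(s)$. It follows that for every $t\le n$ the pair
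\[
(Y_t\cdots Y_1,\ \ Y_{t+2}\cdots Y_{2t+1})
\]
is a fork at level $t$. It can be read from one sample, since $2t+1\le N$.

Now put $H=S_{n+1}$ and $H'=S_{N-n}$, and let $C=Y_{n+1}\cdots Y_{N-n}$, which has one or two symbols. By the Markov property and the same reversal, given $(H,C,H')$ the strings $U=Y_n\cdots Y_1$ and $U'=Y_{N-n+1}\cdots Y_N$ are independent with laws $u\mapsto b_u(H)$ and $u\mapsto b_u(H')$. So, after its first $n$ symbols are reversed, $P$ is a join with $|\Xi|\le\sigma^2$. Apply Lemma~\ref{lem:join}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:prod}]
Let every $H_t$ be the index $h$ of the component, and let $X_n\cdots X_1$ be a draw from $p_h$. Since $p_h$ is a product distribution, this is a source of rank at most $k$. The last $t$ coordinates of the two draws are a fork at level $t$. The law $P$ is a join with $H=H'$ and $|\Xi|=1$. Apply Lemma~\ref{lem:join}.
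\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:mix}]
The first distribution comes from an HMM with $T=I$. For the second, let the hidden state be the pair of the component and the current symbol. The transition matrix is block diagonal, and detailed balance holds in each block. In both cases Theorem~\ref{thm:rev} applies, with $k$ and $k\sigma$ states respectively.

For the third, split each count $x_i$ as $u_i+u_i'$, where $u_i$ is binomial with parameters $x_i$ and $1/2$. Given the component, $u$ and $u'$ are independent products of Poisson distributions with half the rates. Cap all their entries at $\lceil2n\Lambda/\eps\rceil+1$. By Markov's inequality, this changes $(u,u')$ with probability at most $\eps/2$. The capped pair satisfies the assumptions of Theorem~\ref{thm:prod}. Learn it with error $\eps/2$, sample a pair from the hypothesis, and return the sum.
\end{proof}

\appendix
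\section{Necessity of the Assumptions}\label{app:needed}
Assuming that parity with noise is hard, no polynomial-time algorithm learns all HMMs with a hypothesis that can be evaluated efficiently \cite{KMR94,MR06}. The next lemma shows that neither assumption of Theorem~\ref{thm:rev} can be dropped.

\begin{lem}
Suppose the conclusion of Theorem~\ref{thm:rev} holds for (a) all HMMs with a reversible transition matrix and an arbitrary initial law, or for (b) all stationary HMMs. Then for every HMM, with output law $P$, we can find in polynomial time an efficiently computable function within $\ell_1$ distance $\eps$ of $P$.
\end{lem}
\begin{proof}
Take an HMM with states $S_1,\ldots,S_N$, where $N\ge2$. In both constructions the new states are the at most $kN$ pairs $(t,s)$ with $\Pr[S_t=s]>0$.

(a) Join $(t,s)$ and $(t+1,s')$ by an undirected edge of weight $R^t\Pr[S_t=s,S_{t+1}=s']$, and let $(t,s)$ emit symbols as $s$ does. The random walk on this weighted graph is reversible. From any layer $t<N$ it moves forward with probability at least $R/(R+1)$. When it does, it follows the original transition law. Started from the law of $S_1$ in the first layer, its outputs are within total variation distance $N/R$ of $P$. The learner's running time does not depend on $R$. For large $R$ we may therefore give it samples from $P$, with negligible effect on its success probability and its error.

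(b) Move from $(t,s)$ to the next layer by the original transition law. From the last layer, return to the first with a fresh copy of $S_1$. Let each state output its layer together with its symbol. This chain is stationary when $t$ is uniform and $s$ has the law of $S_t$. A window of $N$ outputs can be simulated from two samples from $P$. On the windows that begin in the first layer, its law is $P/N$. Learn this law with error $\eps/N$, restrict the hypothesis to these windows, and multiply by $N$.
\end{proof}

\end{document}
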